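\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\X}{\mathcal{X}}
\newcommand{\scC}{\mathscr{C}}
\newcommand{\scD}{\mathscr{D}}
\newcommand{\scH}{\mathscr{H}}
\newcommand{\scM}{\mathscr{M}}
\newcommand{\scP}{\mathscr{P}}
\newcommand{\scS}{\mathscr{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Sm}{\operatorname{Sm}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\Sym}{\operatorname{Sym}}
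\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\spt}{\operatorname{sp}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\uMGL}{\underline{\mathrm{MGL}}}
\newcommand{\uMU}{\underline{\mathrm{MU}}}
\newcommand{\HZ}{H\Z}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[The Wilson space hypothesis]
{Geometric models for motivic infinite loop spaces and the Wilson space hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field of characteristic zero we prove Hopkins' Wilson space hypothesis: every space in the $\mathbb{P}^1$-spectrum of algebraic cobordism has a pure Tate motive, with integer coefficients.
The proof rests on a model for $\mathbb{P}^1$-deloopings built from finite \'etale covers, which also yields motivic versions of the approximation theorem and of Snaith's splitting in weights at least two.
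\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic zero.
Write $\scH(k)$ and $SH(k)$ for the unstable and stable $\A^1$-homotopy categories, $DM(k)$ for Voevodsky's category of motives with integer coefficients, $M(Y)$ for the motive of a space $Y$, and $T$ for the pointed projective line.
Algebraic $K$-theory is represented in $\scH(k)$ by $\Z\times Gr_{\bullet}$ \cite{MV}.
Schlichting and Tripathi \cite{ST} corrected the proof of this fact and found models of the same kind for hermitian $K$-theory and its $T$-loop spaces.
The value of such a model is that one can compute maps out of it.
For instance, the motive of $Gr_{\bullet}$ is {\em pure Tate}, that is, a direct sum of motives $\Z(j)[2j]$, and the cell structure responsible for this underlies Riou's classification of unstable operations in $K$-theory \cite{Riou}.

In topology, the evenness of $BU$ has a universal counterpart.
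Wilson \cite{Wilson} proved that the spaces $\uMU_{2n}=\Omega^{\infty}\Sigma^{2n}\MU$ representing complex cobordism have free homology concentrated in even degrees.
Hopkins conjectured that the spaces
$$\uMGL_n=\Omega^{\infty}(T^{n}\wedge \MGL)$$
representing algebraic cobordism have pure Tate motives.
This is the {\em Wilson space hypothesis}.
It belongs to a program for comparing algebraic and topological vector bundles on cellular varieties by means of unstable Adams--Novikov resolutions; see \cite{AF,BEHKSY} for the context.
For $n\geq 0$, geometric models of $\uMGL_n$ are known \cite{EHKSY2,BEHKSY}, but they are moduli spaces of finite (derived) local complete intersections and have no visible cell structure.
We know of no earlier proof of the hypothesis for any $n$.

\begin{theorem}
\label{thm:Wilson}
Let $k$ be a field of characteristic zero and let $n\in\Z$.
Then there is an isomorphism in $DM(k)$
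$$M(\uMGL_n)\;\cong\;\bigoplus_{j\geq 0}H_{2j}(\uMU_{2n};\Z)\otimes\Z(j)[2j].$$
\end{theorem}

By \cite{BEHKSY}, the space $\uMGL_0$ is the product of $\Z$ with a plus construction of the Hilbert scheme $\mathrm{Hilb}^{\mathrm{lci}}_{\infty}(\A^{\infty})$ of finite local complete intersections.
Hence this ind-scheme has a pure Tate motive.
We also obtain the analog of Riou's classification for algebraic cobordism.

\begin{corollary}
\label{cor:operations}
Let $k\subset\CC$. For all integers $j,m,n$, complex realization induces bijections
$$H^{2j}(\uMGL_n,\Z(j))\cong H^{2j}(\uMU_{2n};\Z),\qquad
[\uMGL_n,\uMGL_m]_{\scH(k)}\cong[\uMU_{2n},\uMU_{2m}].$$
\end{corollary}

Natural transformations between the functors $\MGL^{2n,n}$ on smooth schemes were classified by Vishik \cite{Vishik}.
Corollary \ref{cor:operations} concerns maps of the representing spaces, which also act on the higher homotopy groups.

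Ravenel and Wilson \cite{RW} pass from $\uMU_{2n}$ to $\uMU_{2n+2}$ by two bar constructions, and we follow the outline of their induction.
The difficulty is that bar constructions only undo simplicial loops, whereas we have to undo $T$-loops.
We do this with finite \'etale covers.
An infinite $T$-loop space $Y$ has transfers along such covers.
For a smooth scheme $U$ we can therefore form the presheaf $U\otimes Y$ of {\em configurations in $U$ with labels in $Y$}:
\begin{equation}
\label{eqn:config}
(U\otimes Y)(S)=\colim_{S\leftarrow W\to U}Y(W).
\end{equation}
The homotopy colimit runs over the finite \'etale $S$-schemes $W$ with a map to $U$, and its transition maps are the transfers.

\begin{theorem}
\label{thm:deloop}
Let $k$ have characteristic zero, let $E\in SH(k)$ be very effective, and let $U$ be smooth and quasi-projective.
Then the natural map
$$U\otimes\Omega^{\infty}E\longrightarrow\Omega^{\infty}(U_+\wedge E)$$
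induces a motivic equivalence of bar constructions.
If $E$ is $1$-connective, the map is itself a motivic equivalence; in particular
$\PP^1\otimes\Omega^{\infty}E\simeq\Omega^{\infty}E\times\Omega^{\infty}(T\wedge E)$.
\end{theorem}

The first assertion applies, for example, to the very effective cover of hermitian $K$-theory, for which $\Omega^{\infty}E$ is the space $\Z\times GrO_{\bullet}$ of \cite{ST}.
Theorem \ref{thm:Wilson} needs only the case of the effective covers of $\MGL$, which is Proposition \ref{prop:MGLcase}.
We show in Proposition \ref{prop:step} that if $M(Y)$ is pure Tate with polynomial Pontryagin ring, then $M(\PP^1\otimes Y)$ is built from the motives of products of the schemes $\Sym^d\PP^1=\PP^d$.
The version of this statement in a range of weights gains one weight, and this drives the induction.

We also obtain a model for free infinite loop spaces.
For a pointed space $\X$, let $C\X$ be the space of finite \'etale covers labelled by $\X$, in which sheets labelled by the base point are discarded.
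Let $D_d\X$ be the $d$-th extended power of $\X$ formed over the \'etale classifying space $B_{et}\Sigma_d$.
Precise definitions are in Section \ref{sec:free}.

\begin{theorem}
\label{thm:approx}
Let $k$ have characteristic zero and let $\X=T^{2}\wedge\X_0$ for a pointed space $\X_0$.
Then $C\X\to\Omega^{\infty}\Sigma^{\infty}\X$ is a motivic equivalence, and in $SH(k)$ we have
$$\Sigma^{\infty}\Omega^{\infty}\Sigma^{\infty}\X\simeq\bigoplus_{d\geq 1}\Sigma^{\infty}D_d\X.$$
\end{theorem}

The topological originals are in \cite{May,Segal,Snaith}.
Formula (\ref{eqn:config}) imitates Segal's prolongation of a $\Gamma$-space, and Theorem \ref{thm:deloop} is close in spirit to the non-abelian Poincar\'e duality of \cite{GL}.
The known recognition principle for motivic infinite loop spaces \cite{GP,EHKSY1} uses transfers along all framed finite syntomic maps.
Spaces with only \'etale transfers were studied, after $T$-stabilization, by Bachmann \cite{Bachmann}.
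Our use of symmetric powers goes back to \cite{SV,Voevodsky}.
We do not treat positive characteristic, nor the remaining steps of the program on vector bundles.
The results that we quote are stated in the appendix.

\section{Spaces with \'etale transfers}
\label{sec:transfers}

We work with $\infty$-categories, so that colimits are homotopy colimits.
Let $\Sm$ be the category of smooth quasi-projective $k$-schemes.
A {\em presheaf} is a presheaf of spaces which takes finite disjoint unions to products.
Presheaves are generated by the representable ones under sifted colimits, and these are computed section-wise.
We write $L$ for motivic localization.
A space or spectrum is {\em $m$-connective} if its $\A^1$-homotopy sheaves vanish in degrees $<m$.

Let $\scC$ be the category of pairs $(S,W)$ with $S\in\Sm$ and $W$ finite \'etale over $S$.
A map $(S_1,W_1)\to(S,W)$ consists of $g:S_1\to S$ and an $S_1$-map $W_1\to g^*W$.
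It is {\em cartesian} if the latter is an isomorphism.
The cartesian maps form a subcategory $\scC^{\mathrm{cart}}$.
For a presheaf $\X$ on $\Sm$, the Weil restriction $R_W\X$ is the presheaf over $S$ given by
$$(S'\to S)\longmapsto\X(W\times_SS').$$
It commutes with sifted colimits in $\X$, it is a smooth $S$-scheme if $\X\in\Sm$, and it preserves motivic equivalences (Fact \ref{fact:norms}).

\begin{definition}
Let $\Span$ be the $(2,1)$-category with the objects of $\Sm$ in which a map from $S$ to $X$ is a diagram $S\leftarrow W\to X$ with $W$ finite \'etale over $S$.
A {\em space with \'etale transfers} is a presheaf on $\Span$.
We write $\scM$ for their category.
A map in $\scM$ is a {\em motivic equivalence} if its restriction to $\Sm$ is one.
\end{definition}

Finite sums and products agree in $\Span$, and hence in $\scM$.
Thus every $Y\in\scM$ is a presheaf of $E_{\infty}$-monoids, and its suspension in $\scM$ is the bar construction $BY$.
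The forgetful functor preserves limits and sifted colimits.
Its left adjoint $F$ has underlying presheaf
\begin{equation}
\label{eqn:free}
F(\X)=\colim_{(S,W)\in\scC^{\mathrm{cart}}}R_W\X.
\end{equation}
Indeed, both sides commute with sifted colimits, and for $X\in\Sm$ both are the presheaf of groupoids of diagrams $S\leftarrow W\to X$.

\begin{lemma}
\label{lem:localization}
The functor $L$ lifts to $\scM$, where it is the localization at the maps $F(f)$ with $f$ a motivic equivalence of presheaves on $\Sm$.
\end{lemma}

\begin{proof}
Motivic equivalences in $\scM$ are closed under sifted colimits and finite products.
Since finite products are sums, they are closed under all colimits, and in particular under cobase change.
By (\ref{eqn:free}) they include the maps $F(f)$.
Hence the unit of the localization at these maps is a motivic equivalence.
By adjunction, its target is motivically local on $\Sm$.
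\end{proof}

For $U\in\Sm$, let $U\otimes-:\scM\to\scM$ be the colimit preserving extension of the functor $U\times-$ on $\Span$.
Since $U\otimes F(\X)=F(U\times\X)$, it preserves motivic equivalences, by Lemma \ref{lem:localization}.

Let $\scD$ be the category of pairs $(S,W\to W')$ with $S\in\Sm$ and $W\to W'$ a map of finite \'etale $S$-schemes.
A map $(S_1,W_1\to W_1')\to(S,W\to W')$ consists of $g:S_1\to S$ and a factorization $W_1\to g^*W\to g^*W'\to W_1'$ of $W_1\to W_1'$ whose middle map is the given one.

\begin{lemma}
\label{lem:formula}
For $Y\in\scM$, the underlying presheaf of $U\otimes Y$ is given by (\ref{eqn:config}).
Moreover, naturally in $U$ and $Y$,
$$U\otimes Y\simeq\colim_{(S,W\to W')\in\scD}R_WY\times_SR_{W'}U,$$
where $R_WY$ is covariant in $W$ through the transfers.
\end{lemma}

\begin{proof}
Both sides of (\ref{eqn:config}) commute with sifted colimits in $Y$.
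So it suffices to identify them naturally on representable $Y=F(X)$.
Then the right side is the classifying space of the category of diagrams $\tilde W\to W\to S$ of finite \'etale maps, together with maps $W\to U$ and $\tilde W\to X$, whose morphisms are invertible on $\tilde W$.
Forgetting $W$ is a functor to the groupoid $F(U\times X)(S)$.
It has the left adjoint $W=\tilde W$, so it induces an equivalence of classifying spaces.

Formula (\ref{eqn:config}) says that $(U\otimes Y)(S')$ is the coend of $Y(W)\times U(W)$ over the finite \'etale $S'$-schemes.
This is the colimit of $Y(W)\times U(W')$ over the fibre $\scD_{S'}$ of $\scD\to\Sm$.
On the other hand, the value at $S'$ of the colimit in the lemma is a colimit over the objects of $\scD$ equipped with a map $S'\to S$.
Its diagram is pulled back from $\scD_{S'}$ along the base change functor.
That functor is right adjoint to the inclusion, hence cofinal.
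\end{proof}

Let $SH^{S^1}(k)$ be the category of motivic $S^1$-spectra.
Let $\scS$ be the category of presheaves of spectra on $\Span$ whose restriction to $\Sm$ lies in $SH^{S^1}(k)$.
The forgetful functor $\scS\to SH^{S^1}(k)$, which we omit from the notation, is conservative and preserves limits and colimits.
We denote its left adjoint by $\bC$.
Every $Y\in\scS$ is the realization of its standard resolution $\bC^{\bullet+1}Y$.

The zeroth space functor $\scS\to\scM$ has a left adjoint $\spt$.
By Lemma \ref{lem:localization} and Fact \ref{fact:Morel}, the spectrum $\spt Y$ is connective and has $m$-th space $LB^mY$ for $m\geq1$.
Its zeroth space is $LY$ if $LY$ is connected.
The functor $U\otimes-$ extends to $\scS$ and commutes with $\spt$.

By Fact \ref{fact:framed}, the functor $\Sigma^{\infty}_+:\Sm\to SH(k)$ extends to a symmetric monoidal functor on $\Span$.
It induces an adjunction
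$$\sigma:\scS\rightleftarrows SH(k):\omega,\qquad \sigma(U\otimes Y)=U_+\wedge\sigma Y,$$
in which $\omega E$ is the usual underlying $S^1$-spectrum of $E$ equipped with transfers.
In particular $\Omega^{\infty}E\in\scM$, and $\spt\Omega^{\infty}E=\omega E$ for connective $E$.

The functors $\bC$, $U\otimes-$, $\sigma$ and $\omega$ preserve colimits and connective objects.
For $\omega$ this is standard.
For $\bC$ it holds because $\bC(X_+)=\spt F(X)$ is connective, and the standard resolution then gives it for the other two.

\section{The \'etale symmetric product}

Let a finite group $G$ act on $V\in\Sm$.
We regard the quotient scheme $V/G$, which may be singular, as a Nisnevich sheaf on $\Sm$.
Let $(V/G)_{et}\subset V/G$ be the subsheaf of sections which lift to $V$ \'etale locally.
The proof of the next proposition is modelled on that of the purity theorem in \cite{MV}.

\begin{proposition}
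\label{prop:quotient}
The inclusion $(V/G)_{et}\subset V/G$ induces an equivalence of suspension spectra in $SH^{S^1}(k)$.
\end{proposition}

\begin{proof}
Let $c(V)\in SH^{S^1}(k)$ be the cofibre.
It has the following two properties.

(a) If $N\to Z$ is an equivariant vector bundle, then $c(Z)\simeq c(N)$.
Indeed, scalar multiplication defines an $\A^1$-homotopy on $N/G$ which preserves the subsheaf.

(b) Let $V'\to V$ be the base change of an \'etale map $V'/G\to V/G$, and assume that it is an isomorphism over an invariant closed subscheme $Z$.
Then
$$c(V')/c(V'-Z)\simeq c(V)/c(V-Z).$$
Indeed, the four quotient schemes form a Nisnevich square.
Evaluation on henselian local schemes shows that it is a pushout of Nisnevich sheaves on $\Sm$.
The square of subsheaves is its pullback to $(V/G)_{et}$, so it is also a pushout.

We show that $c(V)=0$ by induction on the largest order $r$ of the stabilizer of a geometric point, starting with the empty scheme.
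Property (b) includes Mayer--Vietoris for invariant open subsets, so we may assume that $V$ is affine.
Let $Z$ be the union of the fixed schemes $V^H$ with $|H|=r$.
They are pairwise disjoint, and they are smooth because $k$ has characteristic zero.
The group $N_G(H)/H$ acts freely on $V^H$.
Hence $Z\to Z/G$ is \'etale, and $c(Z)=0$.

Let $N$ be the normal bundle of $Z$ in $V$.
Embed $V$ equivariantly as a closed subscheme of a representation $A$.
By averaging, choose an equivariant section $s$ of the projection $A\times Z\to N_{Z/A}$ and an equivariant bundle map $q:A\times Z\to N$ extending the projection $TV|_Z\to N$.
The map $N_{Z/A}\to A$, $(z,v)\mapsto z+s(v)$, is \'etale along the zero section.
Restrict it to its \'etale locus and pull back to $V$.
This gives an equivariant \'etale map $e:V'\to V$, a lift $Z\subset V'$ and an equivariant retraction $\rho:V'\to Z$.
The map
$$V'\to N,\qquad x\mapsto q\bigl(e(x)-\rho(x),\,\rho(x)\bigr)$$
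is equivariant, restricts to the zero section on $Z$, and is \'etale along $Z$.
Both maps $V\leftarrow V'\to N$ preserve the stabilizers of the points of $Z$.
So, near $Z$, they are base changes of \'etale maps of quotients \cite[Exp.~V, \S2]{SGA1}.
After shrinking $V'$ around $Z$, both satisfy the hypotheses of (b).

All stabilizers in $V-Z$ and $V'-Z$ have order $<r$.
The same holds in $N-Z$, since $(T_zV)^H=T_z(V^H)$.
By induction, (b) and (a), we obtain $c(V)\simeq c(V')\simeq c(N)\simeq c(Z)=0$.
\end{proof}

\begin{definition}
For $X\in\Sm$ set
$$\Sym X=\coprod_{d\geq0}X^d/\Sigma_d,\qquad \Sym_{et}X=\coprod_{d\geq0}(X^d/\Sigma_d)_{et}.$$
\end{definition}

By Fact \ref{fact:framed}, the monoid $(\Sym X)(S)$ consists of the effective finite correspondences from $S$ to $X$.
It is an object of $\scM$, with transfers given by push-forward of cycles.

\begin{lemma}
\label{lem:cycles}
For $\alpha\in(\Sym X)(S)$ the following are equivalent.
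\begin{enumerate}
\item The cycle $\alpha$ lies in $\Sym_{et}X$.
\item The normalization of each component of $\alpha$ is \'etale over $S$.
\item The cycle $\alpha$ lies in the image of $F(X)(S)\to(\Sym X)(S)$.
\end{enumerate}
In particular, $\Sym_{et}X$ is a subobject of $\Sym X$ in $\scM$.
\end{lemma}

\begin{proof}
Condition (1) says that $\alpha$ is \'etale locally a sum of graphs.
This implies (2), since normalization commutes with \'etale base change.
Given (2), the disjoint union of the normalizations, repeated according to their multiplicities, proves (3).
Finally, (3) implies (1) because finite \'etale covers split \'etale locally.
\end{proof}

\begin{proposition}
\label{prop:tensorSym}
The map $U\otimes\Sym_{et}X\to\Sym_{et}(U\times X)$ adjoint to $\alpha\mapsto 1_U\times\alpha$ is a section-wise equivalence.
\end{proposition}

\begin{proof}
By (\ref{eqn:config}), the value of the source at $S$ is the classifying space of a category.
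Its objects are the pairs $(W,\alpha)$ with $W$ a finite \'etale $S$-scheme mapping to $U$ and $\alpha\in(\Sym_{et}X)(W)$.
Its morphisms are the maps over $S\times U$ which push one cycle forward to the other.
The map in the proposition pushes $\alpha$ forward to $S\times U\times X$.
We have to show that the subcategory of pairs with a given image $\beta=\sum m_iZ_i$ is contractible.

Let $W_0$ be the disjoint union of the normalizations $Z_i^{\nu}$.
Let $\alpha_0$ be the sum of the graphs of the maps $Z_i^{\nu}\to X$, with multiplicities $m_i$.
By Lemma \ref{lem:cycles}, the pair $(W_0,\alpha_0)$ is an object of the subcategory.
Similarly, for any object $(W,\alpha)$ with $\alpha=\sum n_jA_j$, let $\tilde W=\coprod A_j^{\nu}$, and let $\tilde\alpha$ be the sum of the graphs of the maps $A_j^{\nu}\to X$, with multiplicities $n_j$.

There is no cancellation among effective cycles.
So under push-forward each component maps onto a component, and this map lifts uniquely to the normalizations.
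It follows that $(W,\alpha)\mapsto(\tilde W,\tilde\alpha)$ is a functor and that there are natural transformations
$$(W,\alpha)\longleftarrow(\tilde W,\tilde\alpha)\longrightarrow(W_0,\alpha_0).$$
They connect the identity to a constant functor.
\end{proof}

\section{The map $U\otimes\Omega^{\infty}E\to\Omega^{\infty}(U_+\wedge E)$}
\label{sec:map}

The counit of the adjunction $(\sigma,\omega)$ gives a map $\sigma(U\otimes\omega E)\to U_+\wedge E$.
Its adjoint is a map
\begin{equation}
\label{eqn:assembly}
U\otimes\omega E\longrightarrow\omega(U_+\wedge E)
\end{equation}
which is natural in $U$ and $E$.
For connective $E$ the source is $\spt(U\otimes\Omega^{\infty}E)$, and the adjoint of (\ref{eqn:assembly}) in $\scM$ is the map of Theorem \ref{thm:deloop}.
Fix $U$, and write $K(E)$ for the cofibre of (\ref{eqn:assembly}).
The functor $K$ preserves colimits and connective objects.

If $E$ is connective and $K(E)=0$, then the conclusions of Theorem \ref{thm:deloop} hold for $E$.
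The first is the equivalence of first spaces in (\ref{eqn:assembly}).
If $E$ is $1$-connective, then $U\otimes\Omega^{\infty}E$ is motivically equivalent to the connected space $B(U\otimes\Omega^{\infty}\Sigma^{-1}E)$.
So the second conclusion is the equivalence of zeroth spaces.

Write $f_m$ and $s_m$ for the effective covers and the slices.

\begin{proposition}
\label{prop:MGLcase}
Let $E$ be very effective, $m\geq0$ and $n\in\Z$. Then
$$K(\HZ\wedge E)=0\qquad\text{and}\qquad K\bigl(f_m(T^n\wedge\MGL)\wedge E\bigr)=0.$$
\end{proposition}

\begin{proof}
For the first claim we may take $E=\Sigma^{\infty}_+X$ with $X\in\Sm$.
Consider the maps
$$\spt\Sym_{et}X\longrightarrow\spt\Sym X\longrightarrow\spt\Z_{tr}(X)\longrightarrow\omega(\HZ\wedge\Sigma_+^{\infty}X).$$
The underlying spectrum of $\spt Y$ is the colimit of the $i$-fold desuspensions of the suspension spectra of $B^iY$, and $B^iY$ is a colimit of powers of $Y$.
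So the first map is an equivalence, by Proposition \ref{prop:quotient}.
The second is one because $\Z_{tr}(X)$ is the group completion of $\Sym X$, which is section-wise a free commutative monoid.
The third is one by Fact \ref{fact:framed}.
Since the functors in that Fact are symmetric monoidal, these equivalences carry the map of Proposition \ref{prop:tensorSym} to (\ref{eqn:assembly}).
This proves the first claim.

Put $E'=T^n\wedge\MGL$.
By Fact \ref{fact:MGL} and the first claim, $K(s_jE'\wedge E)=0$ for $j\geq0$.
Hence $K(f_mE'\wedge E)\simeq K(f_jE'\wedge E)$ for all $j\geq m$.
The right side is $j$-connective, so the left side vanishes.
\end{proof}

\section{Setting up the proof of Theorem \ref{thm:Wilson}}

Base change from $\Q$ to $k$ is essentially smooth.
It preserves $\MGL$ and commutes with $\Omega^{\infty}$ and $M$.
We may therefore assume in this section and the next that $k\subset\CC$.
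We write $\Real$ for complex realization and $L_j=\pi_{2j}\MU$, and we set
$$E_n=f_1(T^n\wedge\MGL),\qquad Y_n=\Omega^{\infty}E_n,\qquad Y_n'=\Omega^{\infty}(T\wedge E_n).$$
The spectrum $E_n$ is $1$-connective.
By Proposition \ref{prop:MGLcase} we have a motivic equivalence
\begin{equation}
\label{eqn:bar}
\PP^1\otimes Y_n\simeq Y_n\times Y_n',
\end{equation}
under which the base point of $\PP^1$ induces the inclusion of the first factor.

\begin{lemma}
\label{lem:split}
There are equivalences $\uMGL_n\simeq L_{-n}\times Y_n$ and $Y_{n+1}\simeq Y_n'\times(\PP^{\infty})^r$, where $r$ is the rank of $L_{-n}$.
\end{lemma}

\begin{proof}
The functor $\Omega^{\infty}$ does not distinguish a spectrum from its cover $f_0$, and $f_2E_{n+1}=T\wedge E_n$.
So Fact \ref{fact:MGL} gives fibre sequences of grouplike $E_{\infty}$-spaces
$$Y_n\to\uMGL_n\to L_{-n},\qquad Y_n'\to Y_{n+1}\to\Omega^{\infty}(T\wedge\HZ\otimes L_{-n})\simeq(\PP^{\infty})^r.$$
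It suffices to find sections.
For the first we use $L_{-n}\cong\pi_{-2n,-n}\MGL$.
For the second, multiplication by a basis element $a\in L_{-n}$ lifts to a map $T\wedge\MGL\to E_{n+1}$, which induces the inclusion of the corresponding summand on $s_1$.
Compose it with the orientation $\PP^{\infty}\to\Omega^{\infty}(T\wedge\MGL)$ and sum over the basis.
\end{proof}

\begin{lemma}
\label{lem:real}
The $E_{\infty}$-space $\Real Y_n$ is the identity component of $\uMU_{2n}$, and $\Real\uMGL_n\simeq\uMU_{2n}$.
\end{lemma}

\begin{proof}
There is a natural map of spectra $\Real(\omega E)\to\Real(E)$.
Both sides are exact in $E$, and both are $j$-connective if $E$ is very $j$-effective with $j\geq0$.
Realization preserves colimits and finite products.
Hence, for $1$-connective $E$, the space $\Real\Omega^{\infty}E$ is a connected $E_{\infty}$-space with associated spectrum $\Real(\omega E)$.
By Fact \ref{fact:real}, the natural map is thus an equivalence for $E=T^j\wedge\HZ$ with $j\geq1$.
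Using the slice filtration as in Proposition \ref{prop:MGLcase}, we see that it is one for $E_n$.

The spectrum $\Real E_n$ is $2$-connective.
The cofibre of $\Real E_n\to\Sigma^{2n}\MU$ is built from the realizations of finitely many slices $s_j$ with $j\leq0$, so it has no homotopy in positive degrees.
Thus $\Real E_n=\tau_{\geq2}\Sigma^{2n}\MU$, which proves the first claim.
The second follows from Lemma \ref{lem:split}.
\end{proof}

\begin{definition}
For $w\geq-1$, let $\scP_w$ be the class of motives $P\oplus Q$ in $DM(k)$ such that $P$ is a finite sum of motives $\Z(j)[2j]$ with $0\leq j\leq w$ and $Q$ is very $(w+1)$-effective.
\end{definition}

Over a field we have
\begin{equation}
\label{eqn:Hom}
[\Z(a)[2a],\Z(b)[2b]]=\begin{cases}\Z&a=b\\0&a\neq b,\end{cases}\qquad[\Z(a)[2a],\Z(b)[2b+1]]=0.
\end{equation}

\begin{lemma}
\label{lem:Pw}
The class $\scP_w$ is closed under tensor products, extensions and direct summands.
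It contains $\Z(j)[2j]$ for $j\geq0$ and $M(\PP^{\infty})$.
A motive which lies in $\scP_w$ for every $w$ is pure Tate.
\end{lemma}

\begin{proof}
A motive $M$ lies in $\scP_w$ if and only if $f_{w+1}M$ has the form $Q$ and $M/f_{w+1}M$ has the form $P$.
Indeed, an extension of $P$ by $Q$ splits, because $Q(-j)[1-2j]$ is $1$-connective for $j\leq w$ and so receives no non-zero map from $\Z$.
As $f_{w+1}$ is exact, closure under extensions and summands follows from (\ref{eqn:Hom}).
The claim about tensor products and the two examples are clear.

If $M$ lies in every $\scP_w$, then each slice $s_jM$ is a finite sum of copies of $\Z(j)[2j]$, and we can choose a map $s_jM\to M$ inducing the identity on $s_j$.
The cofibre of $\bigoplus_{j\leq w}s_jM\to M$ is $f_{w+1}M$.
So the cofibre of $\bigoplus_js_jM\to M$ is $(w+1)$-connective for all $w$, and it vanishes.
\end{proof}

Let $Y\in\scM$ satisfy $M(Y)\in\scP_w$.
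For $0\leq j\leq w$ define a free abelian group $H_j(Y)$ by $s_jM(Y)=H_j(Y)\otimes\Z(j)[2j]$.
The addition of $Y$ makes $H(Y)=\bigoplus_{j\leq w}H_j(Y)$ a commutative graded ring, truncated above degree $w$.
We call it {\em polynomial} if it is the truncation of a polynomial ring over $\Z$ on finitely many generators of positive degree.

\begin{lemma}
\label{lem:poly}
If $M(Y_n)\in\scP_w$, then $H(Y_n)$ is polynomial.
\end{lemma}

\begin{proof}
A very $(w+1)$-effective motive has a $(2w+2)$-connective realization.
Hence realization gives isomorphisms $H_j(Y_n)\cong H_{2j}(\Real Y_n;\Z)$ for $j\leq w$, and they respect products.
Now apply Lemma \ref{lem:real} and Wilson's theorem (Fact \ref{fact:real}).
\end{proof}

\section{Polynomial rings and the end of the proof of Theorem \ref{thm:Wilson}}

For $S\in\Sm$ with structure map $\pi$, let $DM(S)$ be the category of $\pi^*\HZ$-modules in $SH(S)$, and write $M_S$ for relative motives.
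Let $\mathcal{DM}\to\Sm$ be the associated cartesian fibration.
Its objects are the pairs $(S,N)$ with $N\in DM(S)$, and a map $(S_1,N_1)\to(S,N)$ consists of $g:S_1\to S$ and $N_1\to g^*N$.
The assignment $(S,N)\mapsto\pi_{\sharp}N$ is a functor to $DM(k)$, left adjoint to the inclusion of the fibre over $\Spec k$.

A {\em system of motives} is a functor $N:\scC\to\mathcal{DM}$ over $\Sm$.
Systems form a stable category in which cofibres are computed object-wise.
Every $Y\in\scM$ defines a system
$$N_Y(S,W)=M_S(R_WY),$$
which preserves cartesian maps.
Here we use that presheaves on smooth $S$-schemes embed, by left Kan extension, fully faithfully and compatibly with base change into presheaves over $S$.
The image contains $R_WY$, since $R_W$ preserves sifted colimits and takes $\Sm$ to smooth $S$-schemes.

For a system $N$ put
$$\Phi(N)=\colim_{(S,W\to W')\in\scD}\pi_{\sharp}\bigl(N(S,W)\otimes\tilde M_S(R_{W'}\PP^1)\bigr)\in DM(k),$$
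where $\tilde M_S$ is the motive reduced with respect to the base point of $\PP^1$.
The functor $\Phi$ is exact and commutes with Tate twists.

\begin{lemma}
\label{lem:Phi}
\begin{enumerate}
\item For $Y\in\scM$, the motive $\Phi(N_Y)$ is the cofibre of the map $M(Y)\to M(\PP^1\otimes Y)$ given by the base point.
\item If all values of $N$ are very $v$-effective, then $\Phi(N)$ is very $(v+1)$-effective.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma \ref{lem:formula} for the map $\Spec k\to\PP^1$.
By Fact \ref{fact:norms}, the motive $M_S(R_{W'}\PP^1)$ is the norm of $\Z\oplus\Z(1)[2]$, and its reduced part is very $1$-effective.
This gives (2).
\end{proof}

\begin{proposition}
\label{prop:step}
Let $Y\in\scM$ and $w\geq-1$.
Assume that $M(Y)\in\scP_w$ and that $H(Y)$ is polynomial.
Then $\Phi(N_Y)\in\scP_{w+1}$.
\end{proposition}

\begin{proof}
We filter the system $N=N_Y$, identify the quotients, and apply $\Phi$.

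{\em The filtration.}
Write $M(Y)=P\oplus Q$ as in the definition of $\scP_w$, and let $p:W\to S$ be finite \'etale.
By Fact \ref{fact:norms} we have $N(S,W)=p_{\otimes}(P\oplus Q)$.
Expand this by the distributive law.
The terms in which $Q$ occurs on at least one sheet are very $(w+1)$-effective.
The others have the form $M_S(V)(j)[2j]$ with $V$ finite \'etale over $S$.
Thus
\begin{equation}
\label{eqn:shape}
N(S,W)\simeq\bigoplus_{0\leq j\leq w}M_S(V_j)(j)[2j]\ \oplus\ Q'
\end{equation}
with $V_j$ finite \'etale over $S$ and $Q'$ very $(w+1)$-effective.

The motive $M_S(V_i)$ is self-dual, and motivic cohomology of smooth $k$-schemes vanishes in negative weights.
Hence there are no maps from $j$-effective motives to shifts of $M_S(V_i)(i)$ for $i<j$.
So for $j\leq w+1$ the effective cover $f_j$ of (\ref{eqn:shape}) is obtained by omitting the summands of index $<j$.
In particular it commutes with all pullbacks.
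Consequently, on the full subcategory of $\mathcal{DM}$ of objects of the form (\ref{eqn:shape}), the functors $f_j$ assemble to a right adjoint of the inclusion of the $j$-effective objects.
We obtain maps of systems
$$f_{w+1}N\to f_wN\to\dots\to f_0N=N.$$
The values of $f_{w+1}N$ are very $(w+1)$-effective.
For $0\leq j\leq w$ we have $f_jN/f_{j+1}N=A_j(j)[2j]$, where $A_j$ is a system which preserves cartesian maps and has values of the form $M_S(V_j)$.

{\em The quotients.}
For $V,V'$ finite \'etale over $S$, the space of maps $M_S(V)\to M_S(V')$ is the discrete group $H^0(V\times_SV',\Z)$.
This is also the group of maps $\Z[V]\to\Z[V']$ of locally constant \'etale sheaves, compatibly with composition and pullback.
We can therefore regard $A_j$ as a map from the stack of finite \'etale schemes, with all morphisms, to the stack of locally constant \'etale sheaves.
These are stacks of ordinary categories.
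The first is the \'etale stack associated with the constant category of finite sets.
Hence $A_j$ is determined, up to isomorphism, by the functor $I\mapsto A_j(\Spec k,I)$ on finite sets.

We have $R_IY=Y^I$, and a map of finite sets acts by summing over its fibres.
By the K\"unneth formula, the functor in question is
$$I\longmapsto\bigl(H(Y)^{\otimes I}\bigr)_j,$$
where maps of finite sets act by multiplication.
Choose polynomial generators of $H(Y)$, of degrees $w_1,\dots,w_r>0$, and let $\Lambda=\N^r$ be the graded monoid of monomials.
Then the functor is $I\mapsto\Z[(\Lambda^I)_j]$, where $(\Lambda^I)_j$ is the finite set of elements of total degree $j$.

Regard $\Lambda=(\Sym_{et}\Spec k)^r$ as an object of $\scM$.
The system $N_{\Lambda}$ is the direct sum of its parts $(N_{\Lambda})_j$ of total degree $j$.
The system $(N_{\Lambda})_j$ is of the same kind as $A_j$, and it gives the same functor on finite sets.
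We conclude that
$$A_j\simeq(N_{\Lambda})_j\qquad\text{for }0\leq j\leq w.$$

{\em Conclusion.}
By Proposition \ref{prop:tensorSym} we have $\PP^1\otimes\Lambda=(\Sym_{et}\PP^1)^r$.
By Proposition \ref{prop:quotient} this has the same motive as $(\Sym\PP^1)^r=(\coprod_d\PP^d)^r$.
So Lemma \ref{lem:Phi}~(1) gives
$$\Phi(A_j)\simeq\bigoplus_{d_1w_1+\dots+d_rw_r=j}\tilde M(\PP^{d_1}\times\dots\times\PP^{d_r}).$$
This is a finite sum of motives $\Z(i)[2i]$ with $i\geq0$.
By Lemma \ref{lem:Phi}~(2), the motive $\Phi(f_{w+1}N)$ is very $(w+2)$-effective.
Thus $\Phi(N)$ is an iterated extension of objects of $\scP_{w+1}$, and Lemma \ref{lem:Pw} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Wilson}]
We show by induction on $w$ that $M(Y_n)\in\scP_w$ for all $n\in\Z$.
For $w=-1$ this holds because the motive of any space is very effective.
Assume it for $w$.
By Lemma \ref{lem:poly} and Proposition \ref{prop:step}, we have $\Phi(N_{Y_n})\in\scP_{w+1}$.
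By Lemma \ref{lem:Phi}~(1) and (\ref{eqn:bar}),
$$\Phi(N_{Y_n})\simeq M(Y_n)\otimes\tilde M(Y_n').$$
This has $\tilde M(Y_n')$ as a direct summand.
Lemma \ref{lem:Pw} gives $M(Y_n')\in\scP_{w+1}$, and then Lemma \ref{lem:split} gives $M(Y_{n+1})\in\scP_{w+1}$.
Since $n$ was arbitrary, the induction is complete.

By Lemmas \ref{lem:Pw} and \ref{lem:split}, the motives of $Y_n$ and $\uMGL_n$ are pure Tate.
The multiplicities are read off from the complex realization, which is given by Lemma \ref{lem:real}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:operations}]
The first bijection follows from Theorem \ref{thm:Wilson}, Lemma \ref{lem:real} and (\ref{eqn:Hom}).
These also show that $H^{2j+1}(\uMGL_n,\Z(j))=0$.

Let $Z=\Sigma^{\infty}_+\uMGL_n$ and $G_q=T^m\wedge(\MGL/f_q\MGL)$.
As $f_q\MGL$ is $q$-connective, the limit of the tower $G_q$ is $T^m\wedge\MGL$.
The tower realizes to the Postnikov tower of $\Sigma^{2m}\MU$.
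With $j=m+q$ we have exact sequences
$$H^{2j}(\uMGL_n,\Z(j))\otimes L_q\longrightarrow[Z,G_{q+1}]\longrightarrow[Z,G_q]\longrightarrow0.$$
Their topological counterparts are short exact, because $\uMU_{2n}$ has no odd cohomology.
By induction on $q$, realization is bijective on $[Z,G_q]$ and the left map is injective.
The injectivity implies that $[\Sigma Z,G_{q+1}]\to[\Sigma Z,G_q]$ is surjective.
So there is no $\lim^1$-term on either side, and passing to the limit gives the second bijection.
\end{proof}

\section{Geometric models for $\Omega^{\infty}\Sigma^{\infty}$}
\label{sec:free}

It remains to prove Theorem \ref{thm:deloop} in general and Theorem \ref{thm:approx}.
The field $k$ is again any field of characteristic zero.

For a pointed presheaf $\X$, let $C\X$ be the cofibre of $F(\Spec k)\to F(\X)$ in $\scM$.
The functor $C$ is left adjoint to the forgetful functor to pointed presheaves, and it preserves motivic equivalences.
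We denote a pointed space and its suspension $S^1$-spectrum by the same letter, so that $\spt C\X=\bC\X$.
The extended power is
$$D_d\X=\colim\ \pi_{\sharp}\,p_{\otimes}(\X_W),$$
where the colimit is over the covers $p:W\to S$ of degree $d$ in $\scC^{\mathrm{cart}}$.
For $X\in\Sm$ it gives the quotient stack, $D_d(X_+)=[X^d/\Sigma_d]_+$.
The splitting in the next lemma follows the topological argument of \cite{CMT}.

\begin{lemma}
\label{lem:filtration}
The presheaf $C\X$ has a natural exhaustive filtration with $C_0\X=*$, $C_1\X=\X$ and $C_d\X/C_{d-1}\X=D_d\X$.
It splits in $SH(k)$.
If $\X$ is motivically equivalent to $T^n\wedge\X_0$, then the $S^1$-spectrum $D_d\X$ is $nd$-connective and $nd$-effective.
\end{lemma}

\begin{proof}
Pointed presheaves are freely generated under sifted colimits by the objects $X_+$ with $X\in\Sm$, and the functors $C$ and $D_d$ preserve sifted colimits.
So it suffices to make natural constructions for $C(X_+)=F(X)$.
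We filter $F(X)$ by the degree of the cover.

Sending $W\to S$ to the finite \'etale $S$-scheme of $d$-element subsets of $W$ defines a natural map $C(X_+)\to C(D_dX_+)$.
Its restriction to $C_d$ is the composite $C_d\to D_d\to CD_d$.
Composing with $CD_d\X\to\Omega^{\infty}\Sigma^{\infty}D_d\X$, we obtain maps $\Sigma^{\infty}C\X\to\Sigma^{\infty}D_d\X$.
By induction they give compatible equivalences $\Sigma^{\infty}C_d\X\simeq\bigoplus_{1\leq i\leq d}\Sigma^{\infty}D_i\X$, and we pass to the colimit.

Finally, $p_{\otimes}(T^n\wedge\X_0)$ is the smash product of $p_{\otimes}\X_0$ with the Thom space of a vector bundle of rank $nd$, by Fact \ref{fact:norms}.
This gives the last claim.
\end{proof}

For $A\in SH^{S^1}(k)$, let $\Gamma(A)\in\scS$ be the cofibre of the unit $\bC A\to\omega\sigma\bC A$.
Note that $\sigma\bC A$ is the $\Gm$-suspension spectrum of $A$, and that $\Gamma$ preserves colimits.

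\begin{lemma}
\label{lem:range}
For $n\geq2$ and $X\in\Sm$, the spectrum $\Gamma(\Gm^{\wedge n}\wedge X_+)$ is $n$-connective.
\end{lemma}

\begin{proof}
Let $\X=S^n\wedge\Gm^{\wedge n}\wedge X_+$ and consider the maps $\X\to C\X\to\Omega^{\infty}\Sigma^{\infty}\X$.
The space $C\X$ is an $n$-fold bar construction, so it is simply connected.
By Lemma \ref{lem:filtration} and the relative Hurewicz theorem, the first map is an isomorphism on $\pi_i$ for $i\leq2n-2$.
By Fact \ref{fact:Freudenthal}, the composite is an isomorphism in this range and an epimorphism for $i=2n-1$.
The same then holds for the second map, so $\Gamma(\X)$ is $2n$-connective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deloop}]
We have to show that the functor $K$ of Section \ref{sec:map} vanishes on very effective spectra.
Let $C\eta$ be the cone of the Hopf map $\eta:\Gm\to S^0$.
We claim that $K(C\eta\wedge E)$ is $m$-connective for all $m$ and all very effective $E$.
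This is clear for $m=0$; assume it for $m$.

By Fact \ref{fact:MGL}, the fibre of $C\eta\to\MGL$ has the form $\Sigma J$ with $J$ very effective.
By Proposition \ref{prop:MGLcase},
$$K(C\eta\wedge C\eta\wedge E)\simeq\Sigma K(C\eta\wedge J\wedge E),$$
and the right side is $(m+1)$-connective.
The cone $C(\eta^2)$ is an extension of $C\eta$ and $\Gm\wedge C\eta$.
So $K(C(\eta^2)\wedge C\eta\wedge E)$ is $(m+1)$-connective too.
Multiplication by $\eta$ on $C\eta$ vanishes on the bottom cell, and it vanishes after projection to the top cell.
Hence $\eta^2$ acts as zero on $C\eta$, and $C\eta$ is a retract of $C(\eta^2)\wedge C\eta$.
This proves the claim for $m+1$.

Thus $K(C\eta\wedge E)=0$, and $\eta$ induces equivalences $K(E)\simeq K(\Gm^{\wedge n}\wedge E)$ for all $n\geq0$.
Take $E=\Sigma^{\infty}_+X$ and $A=\Gm^{\wedge n}\wedge X_+$ with $n\geq2$.
Since $U\otimes\bC A=\bC(U_+\wedge A)$, the spectrum $K(\Gm^{\wedge n}\wedge E)$ is the cofibre of $U\otimes\Gamma(A)\to\Gamma(U_+\wedge A)$.
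It is $n$-connective, by Lemma \ref{lem:range}.
So $K(\Sigma^{\infty}_+X)=0$ for all $X$, and these spectra generate the very effective ones under colimits and extensions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Call an $S^1$-spectrum {\em good} if it is connective and $2$-effective.
By Fact \ref{fact:effective} and Lemma \ref{lem:range}, the spectrum $\Gamma(A)$ is $2$-connective for good $A$.

The spectrum $\bC(T^2\wedge X_+)$ is the colimit of the spectra $\Sigma^{-m}C(S^m\wedge T^2\wedge X_+)$.
So it is $2$-effective, by Lemma \ref{lem:filtration}.
Hence $\bC$ preserves good spectra.
If $Y\in\scS$ is good, the standard resolution $\bC^{\bullet+1}Y$ now shows that the cofibre of $Y\to\omega\sigma Y$ is $2$-connective.
If moreover $\sigma Y=0$, then $Y$ is $1$-connective, so $\Sigma^{-1}Y$ is again good.
Repeating the argument gives $Y=0$.

We apply this to $Y=\Gamma(A)$ with $A=\Gm^{\wedge2}\wedge X_+$.
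It is good, by the above and Fact \ref{fact:effective}.
Since $K$ vanishes on very effective spectra, we have $U\otimes\Gamma(A)\simeq\Gamma(U_+\wedge A)$ naturally in $U$.
Taking $U=\Gm^n$ and passing to direct summands, we find
$$\Gm^{\wedge n}\wedge\sigma\Gamma(A)\simeq\sigma\Gamma(\Gm^{\wedge n}\wedge A).$$
The right side is $(n+2)$-connective, by Lemma \ref{lem:range}.
Smashing with $\Gm$ is a $t$-exact equivalence of $SH(k)$, so $\sigma\Gamma(A)=0$.
Therefore $\Gamma(A)=0$, and $\Gamma$ vanishes on all $2$-effective $S^1$-spectra.

For $\X=T^2\wedge\X_0$ we obtain $\spt C\X\simeq\omega\Sigma^{\infty}\X$.
As $LC\X$ is connected, the zeroth spaces give the first assertion.
The second follows from Lemma \ref{lem:filtration}.
\end{proof}

\appendix

\section{Facts from motivic homotopy theory}

In each of the stable categories used above, the {\em $j$-effective} objects are generated under colimits and desuspensions by the objects $T^j\wedge X_+$ with $X$ smooth.
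The {\em very $j$-effective} objects are generated by them under colimits and extensions.
Over $k$, very $j$-effective objects are $j$-connective.
For $j=0$ we omit $j$.

\begin{fact}[\cite{Morel05,Morel12}]
\label{fact:Morel}
Motivic localization preserves the connectivity of spaces and of $S^1$-spectra.
A spectrum which is $m$-connective for all $m$ is zero.
If $Y$ is a presheaf of $E_{\infty}$-monoids with $LY$ connected, then $LY\simeq\Omega LBY$.
The relative Hurewicz theorem holds: a map of simply connected motivic spaces whose cofibre is $m$-connective as an $S^1$-spectrum is an isomorphism on $\pi_i$ for $i\leq m-2$.
\end{fact}

\begin{fact}
\label{fact:framed}
There is a symmetric monoidal functor $\Span\to SH(k)$ extending $\Sigma^{\infty}_+$ whose composite with $SH(k)\to DM(k)$ factors through the evident functor from $\Span$ to finite correspondences.
It comes from the functors from $\Span$ to framed correspondences and from these to finite correspondences, together with the reconstruction theorem \cite[Theorem 3.5.12, \S4.3, \S5.3]{EHKSY1}.
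The category $DM(k)$ is the category of $\HZ$-modules \cite{RO}, and by Voevodsky's cancellation theorem the $S^1$-spectrum underlying $\HZ\wedge\Sigma^{\infty}_+X$ is the motivic localization of $\Z_{tr}(X)$.
On $\Sm$, the scheme $\Sym X$ represents the effective finite correspondences to $X$ \cite[Theorem 6.8]{SV}.
\end{fact}

\begin{fact}[{\cite[\S\S2--5, 7, 13, 14]{BH}}]
\label{fact:norms}
Let $p:W\to S$ be finite \'etale.
Weil restriction along $p$ preserves motivic equivalences.
There are symmetric monoidal norm functors $p_{\otimes}$ on pointed presheaves, on pointed motivic spaces, on motivic spectra and on $\HZ$-modules, compatible with each other and with base change.
They preserve sifted colimits and very effective objects.
They send $\X_+$ to $(R_W\X)_+$, and $T$ to the Thom space of $p_*O_W$; so $p_{\otimes}(\Z(1)[2])\simeq\Z(d)[2d]$ if $p$ has degree $d$.
They satisfy the distributive law
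$$p_{\otimes}(N_1\oplus N_2)\simeq q_{\sharp}\bigl(p_{1\otimes}N_1\otimes p_{2\otimes}N_2\bigr).$$
Here $q:S'\to S$ is the finite \'etale scheme of decompositions of $W$ into two parts, and $p_1,p_2$ are the two tautological covers of $S'$.
\end{fact}

\begin{fact}[\cite{Hoyois,Spitzweck}]
\label{fact:MGL}
With $L_j=\pi_{2j}\MU$ we have $\pi_{2j,j}\MGL\cong L_j$, and these classes induce equivalences $s_j\MGL\simeq T^j\wedge\HZ\otimes L_j$.
The spectrum $f_j\MGL$ is very $j$-effective.
The Schubert cell structure of $\MGL$ begins with a map $C\eta\to\MGL$ whose cofibre is very $2$-effective.
\end{fact}

\begin{fact}
\label{fact:real}
Let $k\subset\CC$.
Complex realization sends $\MGL$ to $\MU$ and $\HZ$ to the Eilenberg--MacLane spectrum of $\Z$.
For $j\geq1$ it sends the map $T^j\to\Omega^{\infty}(T^j\wedge\HZ)$ to the fundamental class $S^{2j}\to K(\Z,2j)$; see \cite[\S3.4]{Voevodsky} and \cite{Levine14}.
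For every $n\in\Z$, the integral Pontryagin ring of the identity component of $\uMU_{2n}$ is a polynomial ring of finite type on generators of positive even degree \cite{Wilson,RW}.
\end{fact}

The last two facts are used only in Section \ref{sec:free}.

\begin{fact}[\cite{ABH}]
\label{fact:Freudenthal}
Let $\X=T^n\wedge X_+$ with $n\geq2$ and $X\in\Sm$.
By the motivic Freudenthal theorem in characteristic zero, the map $\X\to\Omega^{\infty}\Sigma^{\infty}\X$ is an isomorphism on $\A^1$-homotopy sheaves in degrees $\leq2n-2$ and an epimorphism in degree $2n-1$.
\end{fact}

\begin{fact}
\label{fact:effective}
The underlying $S^1$-spectrum of a $j$-effective object of $SH(k)$ is $j$-effective for $j\geq0$ \cite{Levine08}.
The connective $j$-effective $S^1$-spectra are generated under colimits and extensions by the spectra $\Gm^{\wedge j}\wedge X_+$ with $X\in\Sm$ \cite{BY}.
\end{fact}

\end{document}
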